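\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\boldsymbol E}
\newcommand{\F}{\boldsymbol F}
\newcommand{\M}{\mathcal M}
\newcommand{\dg}{^\circ}

\title{Minimal clusters of five, six and seven planar regions of equal area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the planar soap bubble problem for five, six and seven equal
areas. In each case the minimal cluster is unique and its regions are
connected. For six and seven regions it is a symmetric ring around one
central region. For five regions it has an axis of symmetry, and every
region touches the exterior.
\end{abstract}

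\section{Introduction}

The planar soap bubble problem asks for the shortest system of curves
that bounds $N$ disjoint regions of given areas. The regions are allowed
to have several components.

For $N=1$ the answer is a circle. For every $N$ a minimizer exists and is
made of finitely many circular arcs meeting in threes, by
Almgren~\cite{A} and Morgan~\cite{M}. The case $N=2$ was solved by Foisy
et al.~\cite{F}, and the case $N=3$ by Wichiramala~\cite{W}, with a second
proof by Lawlor~\cite{L}. These are the planar instances of Sullivan's
conjecture on $N\le n+1$ bubbles in $\RR^n$. After the work of Milman and
Neeman~\cite{MN1,MN2}, proofs of that conjecture have appeared in recent
preprints, among them \cite{Wa2,X}. They do not concern $N\ge4$ in the
plane.

For four equal areas, Paolini and Tamagnini~\cite{PT} proved that the
regions of a minimizer are connected and found its topology. Paolini and
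Tortorelli~\cite{PTo} then proved its symmetry. As far as we know, for
each finite $N\ge5$ even the connectedness of equal-area minimizers was
open. There are numerical candidates~\cite{C}, results under assumptions
on the pressures~\cite{S}, and Hales' honeycomb theorem~\cite{H} for
infinitely many regions.

In this paper we treat $N=5,6,7$. Theorem~\ref{thm:main} states that the
minimizer with unit areas is unique up to isometries and relabeling, that
its regions are connected, and that it is the following cluster
(Figure~\ref{fig}):
\begin{itemize}
\item for $N=5$, a \emph{fan} with an axis of symmetry: all regions touch
the exterior, and one of them touches the other four;
\item for $N=6$, the symmetric \emph{flower} with five petals, of
perimeter $15.7767\ldots$;
\item for $N=7$, the symmetric flower with six petals around a regular
hexagon, of perimeter $2\sqrt{7(2\pi+3\sqrt3)}=17.9282\ldots$
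\end{itemize}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick]
\foreach \s in {1,-1}{
\begin{scope}[xscale=\s]
\draw (0,-0.78)--(0,0)--(0.468,0.27)--(0.468,1.09);
\draw (0.468,0.27)--(1.143,-0.12);
\draw (0,-0.78) arc(-121.9:1.9:0.748) arc(-58.9:117.3:0.693)
      arc(50.6:90:0.737);
\end{scope}}
\foreach \k in {0,72,...,288}{
\begin{scope}[xshift=3.8cm,rotate=\k]
\draw (0.633,0) arc(30:42:3.558);
\draw (0.633,0)--(1.226,0) arc(-30:102:0.789);
\end{scope}}
\foreach \k in {0,60,...,300}{
\begin{scope}[xshift=7.6cm,rotate=\k]
\draw (60:0.62)--(0.62,0)--(1.353,0) arc(-30:90:0.781);
\end{scope}}
\end{tikzpicture}
\caption{A fan and the flowers $\F_6$, $\F_7$.}\label{fig}
\end{figure}

The proof in \cite{PT} starts from the isoperimetric inequality for each
component, which loses about $0.8$ in perimeter when $N=7$. We first
enlarge every component by a \emph{lune} along each edge, and only then
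apply that inequality. Adding circular segments to the sides of a figure
is a classical device of Steiner, and Hales uses it in his chordal
isoperimetric inequality~\cite{H}. The new point is Lemma~\ref{lem:lunes},
which bounds the joint cost of the two lunes on an edge, whatever its
length and curvature. The resulting estimate is exact on the flowers.
Clusters whose regions all touch the exterior are treated by a second
estimate, in terms of the pressures. The theorem of \cite{PT} is the base
of an induction on $N$.

Section~\ref{sec:not} recalls the known facts we use, and
Section~\ref{sec:gen} proves the two general estimates.
Section~\ref{sec:est} contains the competitors and the numerical
constants, all of which are values or minima of explicit elementary
functions of one variable. In Section~\ref{sec:disc} we rule out
disconnected clusters and clusters with two or more internal regions.
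Sections~\ref{sec:one} and~\ref{sec:zero} deal with one internal region
and with none.

\section{Notation and known results}\label{sec:not}

An \emph{$N$-cluster} $\E=(E_1,\dots,E_N)$ is a family of essentially
disjoint planar sets of finite area $m(E_i)$ and finite perimeter
$P(E_i)$. The \emph{exterior} $E_0$ is the complement of their union, and
$P(\E)=\frac12\sum_{i=0}^NP(E_i)$. The cluster is \emph{connected} if each
of $E_1,\dots,E_N$ is connected. A \emph{component} always means a
connected component of a region. A bounded component is \emph{external} if
it has an edge in common with $E_0$, and \emph{internal} otherwise. An
edge is external if it bounds $E_0$.

Let $\M(N)$ be the set of minimizers of $P$ under the constraints
$m(E_i)=1$. Let $\M^*(N)$ be the set of \emph{weak} minimizers, for the
constraints $m(E_i)\ge1$, and let $I(N)$ be their perimeter. If all weak
minimizers have unit areas, then $\M(N)=\M^*(N)$.

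The next two theorems are collected in \cite[Section~2]{PT}, with
references to the original sources; see in particular \cite{M,W}.

\begin{theorem}[weak minimizers]\label{thm:weak}
Let $N\ge3$. Then $\M^*(N)\ne\emptyset$, and each $\E\in\M^*(N)$ has the
following properties.
\begin{enumerate}
\item $\E$ is \emph{stationary}: its boundary is a finite graph of
circular arcs or segments meeting in threes at $120\dg$, and there are
pressures $p_0=0,p_1,\dots,p_N$ such that an edge between $E_i$ and $E_j$
has curvature $p_i-p_j$, seen from $E_i$.
\item $E_0$ is connected, $p_i\ge0$, and $m(E_i)=1$ whenever $p_i>0$.
Moreover $P(\E)=2\sum p_i\,m(E_i)$.
\item Bounded components are simply connected. Every component, $E_0$
included, has at least three edges, and two components share at most one
edge. If there are $M$ bounded components, there are $3(M-1)$ edges.
\item If a bounded component of $E_i$ has $n$ edges and shares a length
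$L_j$ with $E_j$, then
\begin{equation}\label{eq:turn}
(6-n)\frac\pi3=\sum_j(p_i-p_j)L_j .
\end{equation}
\end{enumerate}
\end{theorem}

In particular, the adjacency graph of the components is a simple
triangulation of the sphere.

\begin{theorem}[removal of a triangle]\label{thm:remove}
Let $C$ be a bounded component with three edges in a stationary cluster.
The three other edges ending at its vertices, when prolonged, meet at a
point of $C$. Replacing the edges of $C$ by these prolongations gives a
stationary cluster with the same pressures.
\end{theorem}

\begin{theorem}[four regions, \cite{PT}]\label{thm:four}
Every $\E\in\M^*(4)$ is connected and its four regions are external. Two
of them have three edges and two have four.
\end{theorem}

\section{General estimates}\label{sec:gen}

Fix a chord of length $d$ and a positive side of it. A circular arc on
this chord is determined by the signed angle $\alpha\in(-\pi,\pi)$ that it
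makes with the chord. Its length is $d\,\lambda(\alpha)$, and the signed
area between arc and chord is $d^2t(\alpha)$, where
\[
\lambda(\alpha)=\frac{\alpha}{\sin\alpha},\qquad
t(\alpha)=\frac{\alpha-\sin\alpha\cos\alpha}{4\sin^2\alpha}.
\]
With $u(\alpha)=1-\alpha\cot\alpha$ one has
\begin{equation}\label{eq:id}
\begin{gathered}
4t=u',\qquad 2t'\sin^2\alpha=u,\\
\lambda=\cos\alpha+4t\sin\alpha,\qquad
\lambda'=2t'\sin\alpha=\sin\alpha-4t\cos\alpha .
\end{gathered}
\end{equation}
The function $t$ is an odd increasing bijection of $(-\pi,\pi)$ onto
$\RR$.

\begin{lemma}\label{lem:u}
The function $t'$ is strictly log-convex, and it is a power series in
$\alpha^2$ with positive coefficients and constant term $1/6$. Moreover
$\alpha u'-2u=\vartheta\,\alpha uu'$ with
$0\le\vartheta(\alpha)\le3/\pi^2$.
\end{lemma}

\begin{proof}
The expansion of the cotangent gives
\[
u=\sum_{n\ge1}\Big(\frac{n\pi}{n\pi-\alpha}+\frac{n\pi}{n\pi+\alpha}-2\Big)
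=\sum_{n\ge1}c_n\alpha^{2n},\qquad c_n=\frac{2\zeta(2n)}{\pi^{2n}} .
\]
By the first series, $4t'=u''$ is a sum of strictly log-convex functions.
In the second, $c_1=1/3$ and $c_{n+1}\le c_n/\pi^2$. Therefore
\[
0\le\alpha u'-2u=\sum_{n\ge1}2n\,c_{n+1}\alpha^{2n+2}
\le\frac{\alpha^2}{\pi^2}\,\alpha u'\le\frac{3u}{\pi^2}\,\alpha u'.
\qedhere
\]
\end{proof}

\begin{definition}[template]
A \emph{template} is a triple of angles $\beta_*<\alpha_*<\gamma_*$ in
$(-\pi,\pi)$, of one of the two kinds below. Put
$\delta_+=\gamma_*-\alpha_*$, $\delta_-=\alpha_*-\beta_*$ and
\begin{gather*}
w_\pm=\frac{\sin\delta_\mp}{\sin(\delta_++\delta_-)},\qquad
\xi_+=t(\gamma_*)-t(\alpha_*),\qquad \xi_-=t(\alpha_*)-t(\beta_*),\\
\Lambda=w_+\lambda(\gamma_*)+w_-\lambda(\beta_*)-\lambda(\alpha_*).
\end{gather*}
The template is \emph{internal} if
$-45\dg\le\beta_*<0<\gamma_*\le45\dg$ and $\gamma_*-\beta_*\le75\dg$. In
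this case we set
\[
J_+=4\xi_+\sin^2\gamma_*,\qquad J_-=4\xi_-\sin^2\beta_* .
\]
It is \emph{external} if $\beta_*\ge0$, $\delta_-\le30\dg$,
$\delta_+\le37\dg$ and $\xi_+\le2.4\,\xi_-$. In this case we set
\[
\rho=\xi_+/\xi_-,\qquad \mu=\Lambda/\sqrt{\xi_-}.
\]
\end{definition}

The \emph{weights} $w_\pm$ satisfy
\begin{equation}\label{eq:balance}
w_+e^{i\delta_+}+w_-e^{-i\delta_-}=1 .
\end{equation}
Together with the formula for $\lambda$ in \eqref{eq:id}, this gives
\begin{equation}\label{eq:Lambda}
\Lambda=4w_+\xi_+\sin\gamma_*-4w_-\xi_-\sin\beta_* .
\end{equation}

\begin{lemma}[two lunes]\label{lem:lunes}
Fix a template and an arc $\Gamma$ of length $\ell$ and angle $\alpha$,
with $\alpha\ge0$ if the template is external. There are $\theta>0$ and
two arcs $\Gamma_\pm$ on the same chord, whose signed areas differ from
that of $\Gamma$ by $\pm\theta^2\xi_\pm$, and whose lengths satisfy
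\begin{equation}\label{eq:lunes}
w_+\ell_++w_-\ell_-\le\ell+\theta\Lambda .
\end{equation}
Equality holds exactly when $\alpha=\alpha_*$, and then $\theta$ is the
length of the chord. For an external template, $\Gamma_-$ has angle
$\alpha-\delta_-$.
\end{lemma}

\begin{proof}
Exchanging the two sides of the chord turns an internal template into an
internal template. So for these we may assume $\alpha\ge\alpha_*$.

Let $\beta=\alpha-\delta_-$, and define $d=d(\alpha)$ and
$\gamma=\gamma(\alpha)$ by
\[
d^2\big(t(\alpha)-t(\beta)\big)=\xi_-,\qquad
d^2\big(t(\gamma)-t(\alpha)\big)=\xi_+ .
\]
Let $\Gamma_+$ and $\Gamma_-$ have angles $\gamma$ and $\beta$, and choose
$\theta$ so that the chord has length $\theta d$. The function
\[
H(\alpha)=d\,\big(w_+\lambda(\gamma)+w_-\lambda(\beta)-\lambda(\alpha)\big)
\]
equals $\Lambda$ at $\alpha_*$. We must show that this is its strict
maximum.

\emph{Step 1: the derivative of $H$.} Let $x=d^2t(\alpha)$. The areas
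$d^2t(\beta)$ and $d^2t(\gamma)$ differ from $x$ by constants. By
\eqref{eq:id}, the three lengths $d\lambda(\beta)$, $d\lambda(\alpha)$,
$d\lambda(\gamma)$ therefore have derivatives $f(\beta)$, $f(\alpha)$,
$f(\gamma)$, where
\[
f(s)=d'\cos s+\frac{2x'}{d}\sin s .
\]
By \eqref{eq:balance}, $f(\alpha)=w_+f(\alpha+\delta_+)+w_-f(\beta)$.
Hence
\begin{equation}\label{eq:H}
H'=2w_+\sin\Big(\frac{\gamma-\alpha-\delta_+}{2}\Big)f'(s),\qquad
s=\frac{\gamma+\alpha+\delta_+}{2}.
\end{equation}
Since $t'$ is strictly log-convex, for each $\delta>0$ the ratio
\[
\frac{t(\alpha+\delta)-t(\alpha)}{t(\alpha)-t(\alpha-\delta_-)}
\]
is strictly increasing in $\alpha$. So $\gamma-\alpha$ is strictly
decreasing, and the sine in \eqref{eq:H} has the sign of
$\alpha_*-\alpha$. It remains to prove that $f'(s)>0$.

\emph{Step 2: the sign of $f'(s)$.} Differentiating the equation that
defines $d$, we find
\[
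f'(s)=\frac{d\,t'(\alpha)t'(\beta)}{2(t(\alpha)-t(\beta))}
\big(Y(\beta)-Y(\alpha)\big),\qquad
Y(a)=\frac{\sin s-4t(a)\cos s}{t'(a)} .
\]
Put $\eta=s-a$. From \eqref{eq:id}, the identity $t''/t'=u'/u-2\cot a$ and
Lemma~\ref{lem:u} we get
\begin{align*}
-Y'(a)&=\frac{2\sin a}{u}\Big(u'\cos\eta+\frac{au'-2u}{u}\sin\eta\Big)\\
&=\frac{2u'\sin a}{u}\,(\cos\eta+\vartheta a\sin\eta).
\end{align*}
The first factor is positive, and $\eta>0$ for $a\in[\beta,\alpha]$. It is
thus enough to check that $\eta<90\dg$ and $-a\tan\eta<\pi^2/3$ on this
interval.

If $\alpha\ge\alpha_*$, then $a\ge-\pi/4$ and
$\eta\le\delta_++\delta_-\le75\dg$, and $\frac\pi4\tan75\dg<3$. If the
template is external and $0\le\alpha<\alpha_*$, then $a\ge-\pi/6$.
Moreover $\gamma-\alpha\le\gamma(0)\le63\dg$, because
$2.4\,t(30\dg)<t(63\dg)$. So $\eta\le30\dg+\frac12(63\dg+37\dg)=80\dg$,
and $\frac\pi6\tan80\dg<3$.
\end{proof}

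\begin{lemma}[size of the inner lune]\label{lem:size}
For an external template one has $\theta^2\xi_-\le\ell^2/10$ in
Lemma~\ref{lem:lunes}.
\end{lemma}

\begin{proof}
It suffices to show that
$D=\lambda(\alpha)^2/10-t(\alpha)+t(\alpha-\pi/6)$ is positive on
$[0,\pi)$. We have $D(0)>0$ and, by \eqref{eq:id},
\[
D'=t'(\alpha-\pi/6)-(1-2\alpha/5)\,t'(\alpha).
\]
On $[0,\pi/3]$ we have $t'(\alpha)\le\frac16+\frac{\alpha^2}{10}$, by
Lemma~\ref{lem:u} and the value $t'(\pi/3)<0.264$. Also
$(1-\frac{2\alpha}5)(\frac16+\frac{\alpha^2}{10})\le\frac16\le t'$. So
$D'\ge0$ there.

The ratio $t'(\alpha-\pi/6)/t'(\alpha)$ is decreasing. At
$80\dg,100\dg,120\dg,144\dg$ it exceeds $0.586$, $0.466$, $0.339$,
$0.174$. At $60\dg,80\dg,100\dg,120\dg,144\dg$ the decreasing function
$1-2\alpha/5$ is less than $0.582$, $0.442$, $0.302$, $0.163$, $0$. Hence
$D'\ge0$ on $[\pi/3,\pi)$ as well.
\end{proof}

Let $\E\in\M^*(N)$. For $i\ge1$ choose a component $C_i$ of $E_i$ of
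largest area, and put $C_0=E_0$. We call these components \emph{principal}
and the others \emph{secondary}. An edge is principal if it separates two
principal components.

A \emph{weighting} of $\E$ consists of numbers $w_0,\dots,w_N$ and of a
template for each principal edge, external or internal as the edge is. One
of the two components along the edge is given the sign $+$ and the other
the sign $-$, the exterior always having the sign $-$. If these components
are $C_i$ and $C_j$, we require $w_+=w_i$ and $w_-=w_j$. For $i\ge1$, let
$\sigma_i$ be the sum, over the internal principal edges of $C_i$, of
$J_+$ or $J_-$ according to the sign of $C_i$. If $C_i$ is external,
$\ell_i$ is the length of its external edge, and $\rho_i,\mu_i$ are the
constants of the template of that edge. Otherwise
$\ell_i=\rho_i=\mu_i=0$.

\begin{proposition}[lune estimate]\label{prop:lune}
Consider a weighting of $\E\in\M^*(N)$, $N\ge3$, with all $\sigma_i<\pi$,
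and let $\bar w=\max\{\frac12,w_0,\dots,w_N\}$. There are numbers
$0\le v_i\le\ell_i/\sqrt{10}$ such that
\begin{multline}\label{eq:main}
P(\E)\ge\sum_{i=1}^N\Big(2w_i\sqrt{(\pi-\sigma_i)\big(m(C_i)+\rho_iv_i^2\big)}
-\mu_iv_i\Big)\\
+2w_0\sqrt{\pi\Big(N-\sum_iv_i^2\Big)^+}
+(1-\bar w)\sum_{S\text{ secondary}}P(S).
\end{multline}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:lunes} to each principal edge $e$, with the positive
side pointing out of the component of sign $+$. In the boundary curve of
$C_i$, replace each principal edge by $\Gamma_+$ or $\Gamma_-$, according
to the sign of $C_i$. We obtain a closed curve, possibly not simple, of
length $\tilde L_i$. If $C_i$ has an external edge $e$, let
$v_i=\theta_e\sqrt{\xi_-}$. Then $\theta_e\Lambda=\mu_iv_i$, and
Lemma~\ref{lem:size} bounds $v_i$. Otherwise let $v_i=0$.

For an internal principal edge $e$ of $C_i$, write
$z_{e,i}=\theta_e\sqrt{\xi_\pm}$ and $J_{e,i}=J_\pm$, with the sign of
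$C_i$. By \eqref{eq:Lambda}, $\theta_e\Lambda$ is the sum of
$2w_i\sqrt{J_{e,i}}\,z_{e,i}$ over the two sides of $e$. Adding the
inequalities \eqref{eq:lunes}, we get
\[
P(\E)\ge\sum_{i=0}^Nw_i\tilde L_i
-\sum_{i=1}^N\Big(\mu_iv_i+2w_i\sum_e\sqrt{J_{e,i}}\,z_{e,i}\Big)
+(1-\bar w)\sum_SP(S),
\]
since each nonprincipal edge has total coefficient at most $1$ on the
right.

The isoperimetric inequality holds for the signed area of any closed
curve. It gives $\tilde L_0^2\ge4\pi(N-\sum v_i^2)$. For $i\ge1$, together
with the Cauchy--Schwarz inequality, it gives
\begin{align*}
\frac{\tilde L_i}2&\ge\sqrt{\pi\Big(m(C_i)+\rho_iv_i^2+\sum_ez_{e,i}^2\Big)}\\
&\ge\sqrt{(\pi-\sigma_i)\big(m(C_i)+\rho_iv_i^2\big)}
+\sum_e\sqrt{J_{e,i}}\,z_{e,i}.\qedhere
\end{align*}
\end{proof}

The second estimate describes edges as level sets of quadratic
polynomials, as in the Voronoi descriptions of \cite{Mo,MN1}.

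\begin{proposition}[pressure estimate]\label{prop:ext}
Let $\E\in\M^*(N)$, $N\ge3$, be connected with all regions external. Let
$k_i$ be the number of internal edges of $E_i$. Then $p_i>0$ for $i\ge1$
and, with $r_i=1/p_i$,
\begin{equation}\label{eq:ext}
P(\E)\ge\sum_{i=1}^N\Big(\omega_{k_i}r_i+\frac1{r_i}\Big),\qquad
\omega_k=\frac{(5-k)\pi}6+\frac{(k+2)\sqrt3}{12}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the edges.} The adjacency graph of $E_1,\dots,E_N$ is a
triangulated $N$-gon. Given adjacent regions $E_i,E_j$, we can remove all
the others one at a time by Theorem~\ref{thm:remove}, and we arrive at a
standard double bubble. So $p_i>0$, and the edge between $E_i$ and $E_j$
is part of the middle arc of this double bubble. Let $O_i$ be the center
of the external edge of $E_i$, and put
\[
\phi_i(x)=\frac{r_i^2-|x-O_i|^2}{2r_i},\qquad
n_i=\nabla\phi_i=\frac{O_i-x}{r_i},\qquad n_0=0 .
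\]
At the vertices of the double bubble, $n_i$ and $n_j$ are unit vectors at
an angle of $60\dg$. Hence $D_{ij}=|O_i-O_j|$ satisfies
$D_{ij}^2=r_i^2+r_j^2-r_ir_j$. The middle arc is $\{\phi_i=\phi_j\ge0\}$,
and along it $n_i-n_j$ is the unit normal pointing into $E_i$.

Let $\ell_{ij}$ be the length of the edge. Multiply \eqref{eq:turn} by
$r_i$ and sum over $i$. The result is
\begin{equation}\label{eq:exact}
P(\E)=\frac\pi3\sum_i(5-k_i)r_i
+\sum_{\text{internal edges}}\ell_{ij}\frac{D_{ij}^2}{r_ir_j}.
\end{equation}

If $E_i,E_j,E_k$ surround a vertex $V$ counterclockwise, then
$n_i(V),n_j(V),n_k(V)$ are the vertices of a positively oriented
equilateral triangle of side $1$. The barycentric coordinates of the
origin in it are $\tau_k=\frac2{\sqrt3}\,n_i\times n_j$ and its cyclic
permutations. If $V'$ is the other end of the edge between $E_i$ and
$E_j$, then
\[
\ell_{ij}D_{ij}\ge(O_j-O_i)\times(V-V')
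=r_ir_j\big[(n_i\times n_j)(V)+(n_j\times n_i)(V')\big].
\]
So the last sum in \eqref{eq:exact} is at least a sum of contributions of
the vertices. A vertex on $\partial E_0$ contributes
$\frac{\sqrt3}2D_{ij}\ge\frac{\sqrt3}4(r_i+r_j)$. Any other vertex, say of
$E_1,E_2,E_3$, contributes
$\frac{\sqrt3}2(\tau_1D_{23}+\tau_2D_{13}+\tau_3D_{12})$.

\emph{Step 2: the inner vertices.} At such a vertex $V$, let
$Q=\tau_1\tau_2+\tau_1\tau_3+\tau_2\tau_3$. One has
$1-|n_i|^2=\tau_i+Q$, so that
\begin{equation}\label{eq:tau}
r_i(\tau_i+Q)=2\phi_i(V)\quad\text{is positive and independent of }i .
\end{equation}
Order the radii as $r_1\ge r_2\ge r_3$. Then $\tau_1\le\tau_2\le\tau_3$.
If $s=\tau_1+\tau_2$ were negative, we would have $\tau_1<0$ and
$Q\le s-\frac34s^2<0$, against \eqref{eq:tau}. So $\tau_2\ge|\tau_1|$.

The numbers $e_{ij}=D_{ij}-\frac12(r_i+r_j)$ are nonnegative, and they
increase with the larger of the two radii. So $e_{13}\ge e_{23}$ and
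$\tau_1e_{23}+\tau_2e_{13}+\tau_3e_{12}\ge0$. By Chebyshev's sum
inequality,
\[
\tau_1D_{23}+\tau_2D_{13}+\tau_3D_{12}
\ge\frac12\sum_{i=1}^3(1-\tau_i)r_i\ge\frac{r_1+r_2+r_3}3 .
\]

\emph{Step 3: conclusion.} The region $E_i$ has two vertices on
$\partial E_0$ and $k_i-1$ other vertices. Thus \eqref{eq:exact} gives
$P(\E)\ge2\sum\omega_{k_i}r_i$. By Theorem~\ref{thm:weak} the areas are
$1$ and $P(\E)=2\sum1/r_i$. The average of these two relations is
\eqref{eq:ext}.
\end{proof}

For $k=2,\dots,6$ the number $\sqrt{\omega_k}$ exceeds $1.46565$,
$1.32999$, $1.17882$, $1.00516$, $0.79441$ respectively, by less than
$10^{-5}$. For $N\le7$, \eqref{eq:ext} implies
\begin{equation}\label{eq:roots}
P(\E)\ge2\sum_i\sqrt{\omega_{k_i}} .
\end{equation}

\section{Estimates on $\M^*(5)$, $\M^*(6)$ and $\M^*(7)$}\label{sec:est}

\begin{definition}[the flowers]
Let $N\in\{6,7\}$, $n=N-1$ and $\varphi=\pi/n$. Define $R_-<R_+$ by
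\[
nR_\pm^2\big(\sin\varphi\cos\varphi+4\sin^2\varphi\;t(\varphi\pm30\dg)\big)
=\begin{cases}N&\text{for }R_+,\\ 1&\text{for }R_-.\end{cases}
\]
On each of $n$ equally spaced rays take the segment between the radii
$R_-$ and $R_+$. Join consecutive inner ends by arcs of angle
$\varphi-30\dg$, and consecutive outer ends by arcs of angle
$\varphi+30\dg$, with angles measured outwards. The resulting cluster
$\F_N$ has a central region and $n$ petals, all of area $1$. Its edges
meet at $120\dg$.
\end{definition}

Adding the lengths of the edges gives $P(\F_6)=15.7767\ldots$ and
$P(\F_7)=17.9282\ldots$

\begin{proposition}[the competitors]\label{prop:comp}
We have $I(N)\le K_N$, where
\[
K_5=13.571,\qquad K_6=15.777,\qquad K_7=17.929 .
\]
\end{proposition}

\begin{proof}
For $N=6,7$ use the flowers. For $N=5$, join the origin to $(0,-0.78)$ and
to $V_\pm=(\pm0.27\sqrt3,0.27)$. Join $V_\pm$ to $(\pm0.27\sqrt3,1.09)$
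and to $(\pm0.66\sqrt3,-0.12)$. This tree has length $5.06$, and its five
ends span a convex pentagon, which it cuts into five polygons. On each
side of the pentagon erect an outward arc, as follows.
\[
\begin{array}{l|cccc}
&\text{area of polygon}&(\text{side})^2&\text{angle}&\text{length of arc}\\ \hline
\text{top}&>0.89321&0.8748&39.4\dg&<1.01331\\
\text{lateral (two)}&>0.27695&1.9204&88.1\dg&<2.13202\\
\text{bottom (two)}&>0.62821&1.7424&61.9\dg&<1.61665
\end{array}
\]
The angles are acute, so the circular segments do not overlap. At the
three angles $t$ exceeds $0.12235$, $0.37653$, $0.21360$, so all five
areas exceed $1$. The total length is less than $13.571$.
\end{proof}

From now on $N\in\{5,6,7\}$ and $\E\in\M^*(N)$. We work under the
hypothesis
\begin{equation}\label{eq:hyp}
I(N-1)\ge K_N-2.4,
\end{equation}
which is verified by induction in the proof of Theorem~\ref{thm:main}.
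Giving $E_i$ to the exterior leaves a weak competitor with $N-1$ regions.
So $\ell_i\le I(N)-I(N-1)\le2.4$, and in \eqref{eq:main} we have
$v_i\le0.76$.

If $v_i=0$ for $i>n$, the concavity of the square root gives
\begin{equation}\label{eq:split}
\sqrt{N-\sum_iv_i^2}\ \ge\ \frac1{\sqrt n}\sum_{i=1}^n\sqrt{\frac Nn-v_i^2}.
\end{equation}
This separates the variables in \eqref{eq:main}. Given an external
template and $n\in\{N-1,N\}$, we therefore define
\begin{gather*}
\Phi_\sigma(v)=2w_+\sqrt{(\pi-\sigma)(1+\rho v^2)}-\mu v
+2w_-\sqrt{\frac\pi n\Big(\frac Nn-v^2\Big)},\\
\Psi(\sigma)=\min_{0\le v\le0.76}\Phi_\sigma(v).
\end{gather*}
The function $\Psi$ is concave, being a minimum of concave functions. Both
terms of $\Phi_\sigma''$ decrease in $v$, so $\Phi_\sigma'$ is strictly
concave. Thus $\Phi_\sigma$ has at most one interior local minimum, at the
first zero of $\Phi_\sigma'$. Since $\Phi_\sigma'(0)=-\mu<0$, one computes
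$\Psi(\sigma)$ by comparing this value with $\Phi_\sigma(0.76)$.

The four vertices of a petal of $\F_N$ lie on a circle. This circle makes
an angle $\delta_N$ with the radial edges and an angle $60\dg-\delta_N$
with the other two, where
\[
\tan\delta_N=\frac{R_+-R_-}{R_++R_-}\cot\varphi,\qquad
\delta_6\approx23.7161\dg,\quad\delta_7\approx32.7307\dg .
\]
Put
\[
x_N=\frac1{2\cos\delta_N},\qquad
y_N=\frac{\sin(60\dg-\delta_N)}{\cos\delta_N},\qquad
\delta'=\arccos\frac1{2y_7}\approx23.362\dg .
\]
We use four external templates, whose constants are approximately as
follows.
\[
\begin{array}{c|c|cccc}
&(\beta_*,\alpha_*,\gamma_*)&w_+&w_-&\rho&\mu\\ \hline
U&(45\dg,75\dg,105\dg)&1/\sqrt3&1/\sqrt3&1.94439&1.01570\\
X_6&(36\dg,66\dg,126\dg-\delta_6)&x_6=0.54612&y_6=0.64637&2.3388&1.2188\\
X_7&(30\dg,60\dg,120\dg-\delta_7)&x_7=0.59437&y_7=0.54465&1.4455&0.7918\\
X'&(50\dg-\delta',50\dg,50\dg+\delta')&y_7&y_7&1.3622&0.5352
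\end{array}
\]
Let $J=\pi/6-\sqrt3/4$. Table~\ref{tab} lists the values of $\Psi$ that we
need.

\begin{table}[ht]
\[
\begin{array}{ccc|ccl|ccl}
\text{template}&N&n&\sigma&v&\Psi(\sigma)\ge&\sigma&v&\Psi(\sigma)\ge\\ \hline
U&5&5&0&0.42&2.7758&4J&0.76&2.6278\\
U&6&6&0&0.39&2.7029&5J&0.49&2.5237\\
U&7&7&0&0.38&2.6457&6J&0.48&2.4306\\ \hline
X_6&5&4&0.09&0.53&2.937&0.39&0.76&2.791\\
X_6&6&5&0.09&0.47&2.790&0.39&0.76&2.660\\
X_6&7&6&0.09&0.45&2.686&0.39&0.53&2.566\\ \hline
X_7&7&6&0.138&0.43&2.759&0.302&0.46&2.695\\
X_7&7&6&0.350&0.47&2.675&&&\\
X'&7&6&0.3155&0.35&2.596&&&
\end{array}
\]
\caption{Lower bounds for $\Psi$, with the approximate minimum point $v$.}
\label{tab}
\end{table}

\section{Disconnected clusters}\label{sec:disc}

Step~3 below plays \eqref{eq:turn} against the formula for $P(\E)$ in
terms of the pressures, an idea taken from \cite{PT}.

\begin{proposition}\label{prop:conn}
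Assume \eqref{eq:hyp}. Then $\E$ is connected and has at most one internal
region.
\end{proposition}

\begin{proof}
The principal edges correspond to the edges of a simple planar graph on
$N+1$ vertices. So their number is $3(N-1)-\varepsilon$, with
$\varepsilon\ge0$. Let $q$ be the number of internal principal components,
and let $k_i\le N-1$ be the number of internal principal edges of $C_i$.
Then
\[
\sum_ik_i=2(2N-3+q-\varepsilon).
\]
Put $A_i=\min\{m(C_i),1\}$. Let $2\sqrt\pi\,Z_i$ be the total perimeter of
the secondary components of $E_i$, and let $Z=\sum Z_i$.

\emph{Step 1: the lune estimate.} Take all weights equal to $1/\sqrt3$.
Use $U$ on the external edges and $(-30\dg,0,30\dg)$ on the internal ones,
so that $\sigma_i=k_iJ$. Apply \eqref{eq:main}, then \eqref{eq:split} with
$n=N$, and then $\sqrt{A_i+s}\ge\sqrt{1+s}-(1-\sqrt{A_i})$. We obtain
\[
P(\E)\ge\sum_i\Phi_{k_iJ}(v_i)+g,\qquad
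g=1.4982\,Z-2.0467\sum_i\big(1-\sqrt{A_i}\big).
\]
By Table~\ref{tab} and concavity, $\Psi(kJ)\ge a-kb$ for $0\le k\le N-1$,
where
\[
(a,b)=(2.7758,\,0.037),\quad(2.7029,\,0.03584),\quad(2.6457,\,0.03585)
\]
for $N=5,6,7$. In each case $K_N-Na+(4N-6)b\le0.21$.

If $C_i$ is internal, then $v_i=0$. The function $\Phi_{kJ}(0)-(a-kb)$ is
concave in $k$. It exceeds $0.17$ at $k=0$, and $0.19$ at $k=3$ and at
$k=N-1$. Since $P(\E)\le K_N$ and $0.0716\le2b\le0.074$, we conclude that
\begin{equation}\label{eq:budget}
0.0716\,\varepsilon+(\kappa-0.074)\,q+g\le0.21 .
\end{equation}
Here $\kappa=0.17$ in general. If $\E$ is connected, then all $k_i\ge3$
for internal regions, and we may take $\kappa=0.19$. In that case $g=0$,
and \eqref{eq:budget} gives $q\le1$.

Suppose from now on that there are $h\ge1$ secondary components.

\emph{Step 2: the secondary components are small.} Those of $E_i$ have
total area at least $1-A_i$, and none is larger than $C_i$. By the
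isoperimetric inequality,
\[
Z_i\ge\frac{1-A_i}{\sqrt{A_i}}\ge2\big(1-\sqrt{A_i}\big),\qquad
Z_i^2\ge1-A_i .
\]
The first inequality gives $g\ge0.474\,Z$, so $Z<0.444$ by
\eqref{eq:budget}. The second then gives $A_i>0.8$ and
$1-\sqrt{A_i}\le Z_i^2/1.894$. Hence
\begin{equation}\label{eq:g}
g\ge1.498\,Z-1.081\,Z^2,
\end{equation}
and the right-hand side is increasing for $Z\in[0,0.444]$.

\emph{Step 3: they are not too small.} Let $p=p_i$ be the largest
pressure. Every other pressure is at most $P(\E)/2-p$. Also
$P(C_i)\ge2\sqrt{0.8\,\pi}>\pi$. By \eqref{eq:turn},
$(2p-P(\E)/2)\,P(C_i)\le\pi$, and so
\[
p\le\frac{P(\E)}4+\frac12<5 .
\]
The cluster has $3(N+h-1)$ edges, of which $3h+\varepsilon$ are not
principal. By planarity, at most $3h-3$ of these separate two secondary
components. If $n_S$ denotes the number of edges of $S$, it follows that
$\sum_S(6-n_S)\ge3-\varepsilon$. Summing \eqref{eq:turn} over the
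secondary components, we find
\[
(3-\varepsilon)\frac\pi3\le5\cdot2\sqrt\pi\,Z .
\]
For $\varepsilon\le3$ this gives $Z\ge0.059\,(3-\varepsilon)$, and then
$g\ge0.077\,(3-\varepsilon)$ by \eqref{eq:g}. For $\varepsilon>3$ we use
$g\ge0$. In both cases the left-hand side of \eqref{eq:budget} is at least
$3\cdot0.0716>0.21$, a contradiction.
\end{proof}

\section{Clusters with one internal region}\label{sec:one}

In this section we assume \eqref{eq:hyp}, and we suppose that $E_N$ is
internal. By Proposition~\ref{prop:conn}, the other $n=N-1$ regions form a
cycle along the exterior, and there are $2n$ internal edges. Let $j\le n$
be the number of edges of $E_N$. For any weighting, \eqref{eq:main} and
\eqref{eq:split} give
\begin{equation}\label{eq:hub}
P(\E)\ge2w_N\sqrt{\pi-\sigma_N}+\sum_{i=1}^n\Phi_{\sigma_i}(v_i),
\end{equation}
where each $\Phi$ is formed with the external template of $E_i$.

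\begin{proposition}\label{prop:j4}
We have $j\ge5$. In particular $N\ne5$.
\end{proposition}

\begin{proof}
Suppose $j\le4$. Use $X_6$ on the external edges. Between two external
regions use $(-\delta_6,0,\delta_6)$, which has $w_\pm=x_6$ and
$J_\pm=J'<0.04569$. On the edges of $E_N$, with $E_N$ of sign $+$, use
\[
(-33\dg,\ 42\dg-\delta,\ 42\dg),\qquad
\delta=\arcsin(x_6\sin75\dg)\approx31.837\dg .
\]
This template has $w_-=x_6$, $w_+>0.70819$, $J_+<0.18263$ and
$2J'<J_-<0.15442$. So the first term of \eqref{eq:hub} exceeds $2.199$.

For $i\le n$ we have $2J'\le\sigma_i\le5J'+J_-$, so
$\sigma_i\in[0.09,0.39]$. Moreover
\[
\sum_{i=1}^n\sigma_i=2(2n-j)J'+jJ_-\le(4n-8)J'+4J_-,
\]
which is less than $0.984$, $1.166$, $1.349$ for $N=5,6,7$. On
$[0.09,0.39]$ we bound $\Psi$ from below by linear interpolation in
Table~\ref{tab}. Then \eqref{eq:hub} gives
\begin{align*}
P(\E)&\ge2.199+4\cdot2.937-\tfrac{0.146}{0.3}(0.984-0.36)>13.64&&(N=5),\\
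P(\E)&\ge2.199+5\cdot2.790-\tfrac{0.130}{0.3}(1.166-0.45)>15.83&&(N=6),\\
P(\E)&\ge2.199+6\cdot2.686-\tfrac{0.120}{0.3}(1.349-0.54)>17.99&&(N=7).
\end{align*}
Each of these contradicts Proposition~\ref{prop:comp}.
\end{proof}

\begin{proposition}\label{prop:j5}
If $N=7$, then $j\ne5$.
\end{proposition}

\begin{proof}
Suppose $j=5$. Number the external regions cyclically, so that $E_1$ is
the one not adjacent to $E_7$. Then $E_2$ and $E_6$ are adjacent, and this
accounts for all twelve internal edges.

Give weight $y_7$ to $E_0,E_2,E_6$ and weight $x_7$ to the other regions.
Use $X'$ on the external edges of $E_2$ and $E_6$, and $X_7$ on the other
external edges. On the internal edges use the following templates.
\[
\begin{array}{c|c|cc}
(w_+,w_-)&(\beta_*,\alpha_*,\gamma_*)&J_+<&J_-<\\ \hline
(x_7,x_7)&(-\delta_7,0,\delta_7)&0.11643&0.11643\\
(y_7,x_7)&(\delta_7-60\dg,0,30\dg)&0.09059&0.06870\\
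(y_7,y_7)&(-\delta',0,\delta')&0.04373&0.04373
\end{array}
\]
Then
\begin{gather*}
\sigma_1<0.138,\qquad\sigma_2=\sigma_6<0.3155,\qquad
\sigma_3=\sigma_5<0.302,\\
\sigma_4<0.350,\qquad\sigma_7<0.487 .
\end{gather*}
The function $\Psi$ is decreasing, so \eqref{eq:hub} and Table~\ref{tab}
give
\[
P(\E)\ge1.936+2.759+2\cdot2.596+2\cdot2.695+2.675=17.952>K_7,
\]
a contradiction.
\end{proof}

\begin{proposition}[the flowers are optimal]\label{prop:flower}
If $N\in\{6,7\}$ and $j=n$, then $\E$ is congruent to $\F_N$.
\end{proposition}

\begin{proof}
The clusters $\E$ and $\F_N$ have the same topology. Give weight $x_N$ to
the petals and weight $y_N$ to $E_0$ and $E_N$. Use $X_N$ on the external
edges and $(-\delta_N,0,\delta_N)$ between petals. On the edges of $E_N$,
with $E_N$ of sign $+$, use
$(\varphi-90\dg+\delta_N,\ \varphi-30\dg,\ \varphi)$. All petals have the
same $\sigma_i=\sigma$.

First follow the proof of \eqref{eq:hub} for $\F_N$ itself. Each edge has
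the angle $\alpha_*$ of its template, so \eqref{eq:lunes} is an equality.
Each modified boundary is the circle through the vertices of the region.
If $R$ is its radius, then $z_{e,i}^2=J_{e,i}R^2$, so the Cauchy--Schwarz
inequality is an equality too. Finally, $v_1,\dots,v_n$ have a common
value $v_*$. Therefore
\[
P(\F_N)=2y_N\sqrt{\pi-\sigma_N}+n\,\Phi_\sigma(v_*).
\]

Now let $R$ be the radius of the circle of a petal. We have
$1+\rho v_*^2=(\pi-\sigma)R^2$ and $N-nv_*^2=\pi R_+^2$. The chord of an
external edge has length $2R\sin\gamma_*=2R_+\sin\beta_*$. So
\eqref{eq:Lambda} gives
\[
\Phi_\sigma'(v_*)=\frac{2x_N\rho v_*}{R}-\mu-\frac{2y_Nv_*}{R_+}=0 .
\]
The relevant values are
\[
\begin{array}{c|cccc}
N&\sigma&v_*&\Phi_\sigma(v_*)&\Phi_\sigma(0.76)\\ \hline
6&0.2022\ldots&0.505\ldots&2.746\ldots&2.753\ldots\\
7&0.3015\ldots&0.456\ldots&2.695\ldots&2.716\ldots
\end{array}
\]
Since $\Phi_\sigma(0.76)>\Phi_\sigma(v_*)$, the strictly concave function
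$\Phi_\sigma'$ is positive somewhere to the right of $v_*$. So it is
negative to the left of $v_*$, and to the right it is first positive and
then possibly negative. Hence $v_*$ is the only minimum point of
$\Phi_\sigma$ in $[0,0.76]$, and \eqref{eq:hub} gives $P(\E)\ge P(\F_N)$.

As $\E$ is a weak minimizer, equality holds at every step. Thus
$m(E_i)=1$ and $v_1=\dots=v_n=v_*$. By Lemma~\ref{lem:lunes}, every edge
has the same angle as in $\F_N$, and its chord has length $\theta_e$. For
an external edge, $\theta_e$ is determined by $v_*$. For an internal edge
it is determined by the equality case of the Cauchy--Schwarz inequality,
\[
z_{e,i}^2=J_{e,i}\,\frac{1+\rho_iv_i^2}{\pi-\sigma_i}.
\]
So corresponding edges of $\E$ and $\F_N$ have equal lengths and equal
signed curvatures. They meet at $120\dg$ in both clusters, which are
therefore congruent.
\end{proof}

\section{Clusters with no internal region}\label{sec:zero}

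\begin{proposition}\label{prop:zero}
If $N\in\{6,7\}$, a connected $\E\in\M^*(N)$ has an internal region.
\end{proposition}

\begin{proof}
Otherwise $(k_i)$ is the degree sequence of a triangulated $N$-gon. The
hexagon has three triangulations up to symmetry, with degrees
\[
(5,3,3,3,2,2),\quad(4,4,4,2,2,2),\quad(4,4,3,3,2,2).
\]
For each of them \eqref{eq:roots} gives $P(\E)>15.85>K_6$. The heptagon
has four, with degrees
\begin{gather*}
(6,3,3,3,3,2,2),\quad(5,4,4,3,2,2,2),\\
(5,4,3,3,3,2,2),\quad(4,4,4,3,3,2,2).
\end{gather*}
For each of them \eqref{eq:roots} gives $P(\E)>18.09>K_7$.
\end{proof}

The pentagon has one triangulation up to symmetry, with degrees
$(4,2,3,3,2)$ in cyclic order. We call a connected cluster with all
regions external and with this adjacency graph a \emph{fan}, and we label
its regions in this order. The formula for the derivatives of the areas in
the next proof is the planar form of one used in \cite{MN2,Wa1}.

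\begin{proposition}[uniqueness of the fan]\label{prop:fan}
Up to isometries preserving the labels, $\M^*(5)$ contains at most one
fan.
\end{proposition}

\begin{proof}
\emph{Step 1: the range of the radii.} By Propositions~\ref{prop:ext}
and~\ref{prop:comp}, the radii of a minimal fan belong to the convex set
\[
\Omega=\Big\{r\in(0,\infty)^5:\ \sum_i(\omega_{k_i}r_i+1/r_i)\le K_5\Big\}.
\]
For $r\in\Omega$ write $r_i=e^{s_i}/\sqrt{\omega_{k_i}}$. Since
$2\cosh s\ge2+s^2$, we have $\sum\sqrt{\omega_{k_i}}\,s_i^2\le0.0308$. By
the Cauchy--Schwarz inequality, $e^{|s_i-s_j|}<1.25$. Also
$(\sqrt{\omega_2}+\sqrt{\omega_3})/\sqrt{\omega_4}<2.38$. So for each
triangle $T=\{i,j,k\}$ of the triangulation, in any order,
\begin{equation}\label{eq:range}
p_j+p_k<3p_i,\qquad p_j<2p_i .
\end{equation}

\emph{Step 2: a monotonicity property.} Fix $r\in\Omega$ and such a $T$.
Let $m^T_i$ be the area of the $i$-th region in the standard triple bubble
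with radii $r_i,r_j,r_k$. Let $m_i^{ij}$ be its area in the standard
double bubble with radii $r_i,r_j$. We claim that
\begin{equation}\label{eq:mono}
\frac{\partial m_i^T}{\partial p_j}\ge
\frac12\,\frac{\partial m_i^{ij}}{\partial p_j}>0 .
\end{equation}

On polynomials $f=-\frac12p_f|x|^2+(\text{affine function})$ consider the
bilinear form
\[
\langle f,g\rangle=\nabla f\cdot\nabla g+p_fg+p_gf,
\]
which does not depend on $x$. In the notation of
Proposition~\ref{prop:ext}, standard bubbles are characterized by
$\langle\phi_i,\phi_i\rangle=1$ and $\langle\phi_i,\phi_j\rangle=\frac12$.
Their $i$-th region is the set where $\phi_i$ is nonnegative and largest.
Put $c_i=\frac12(3p_i-p_j-p_k)$, which is positive by \eqref{eq:range},
and
\[
\psi=\frac1c\Big(1-\sum_{l\in T}c_l\phi_l\Big),\qquad
c=\sum_{l\in T}c_lp_l .
\]
Then $\langle\psi,\phi_l\rangle=0$ for $l\in T$, $p_\psi=-1$ and
$\langle\psi,\psi\rangle=-1/c$. It follows that
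\[
\psi=\frac12|x-x_0|^2+\frac1{2c}>0,\qquad x_0=\frac1c\sum_lc_lp_lO_l .
\]
In particular $x_0$ is inside the triangle $O_iO_jO_k$.

Replacing $\phi_j$ by $\phi_j-\epsilon\psi$ raises $p_j$ by $\epsilon$. It
preserves the nondegenerate Gram matrix of the $\phi_l$ up to
$O(\epsilon^2)$, so it is tangent to the family of standard bubbles. The
only edge of the $i$-th region that moves is the one shared with the
$j$-th, and it moves outwards with speed $\psi$. So the two derivatives in
\eqref{eq:mono} are the integrals of $\psi$ over this edge, in the triple
and in the double bubble.

The inner vertex $V$ of the triple bubble is also inside $O_iO_jO_k$.
Indeed, if its smallest coordinate $\tau_1$ were nonpositive, then
$\tau_3\ge\frac12$ and $0<Q\le\frac13$. By \eqref{eq:tau} two radii would
have ratio at least $1+\tau_3/Q\ge\frac52$, against \eqref{eq:range}. So
all $\tau_l$ are positive, and $\sum\tau_ln_l(V)=0$ places $V$ inside the
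triangle.

The product $n_i\times n_j$ has opposite signs at the two ends of the edge
between the $i$-th and $j$-th regions. So this edge crosses the line
$O_iO_j$, which is the axis of the double bubble. It therefore contains
the half of the middle arc that lies on the side opposite to $V$ and
$x_0$. On that half $\psi$ is larger than at the mirror points. This
proves \eqref{eq:mono}.

\emph{Step 3: convexity.} Let $2G(r)$ be the sum of the perimeters of the
triple bubbles of the three triangles, minus the perimeters of the double
bubbles of the two diagonals. Let $M_i(r)$ be the same signed sum of the
areas of the $i$-th regions. For standard bubbles $dP=\sum p_l\,dm_l$ and
$P=2\sum p_lm_l$, so $dP=-2\sum m_l\,dp_l$. Hence
\[
\frac{\partial G}{\partial r_i}=\frac{M_i}{r_i^2}.
\]
Each diagonal belongs to two triangles. So \eqref{eq:mono} shows that the
mixed second derivatives satisfy $G_{ij}\le0$ on $\Omega$. As $G$ is
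homogeneous of degree one, $\sum_jG_{ij}r_j=0$, and
\[
\sum_{i,j}G_{ij}r_ir_jz_iz_j=-\sum_{i<j}G_{ij}r_ir_j(z_i-z_j)^2\ge0 .
\]
Thus $G+\sum1/r_i$ is strictly convex on $\Omega$, and it has at most one
critical point there.

Removing a three-sided region from a fan changes the areas exactly as
removing it from the triple bubble of its triangle does. After two
removals the middle triple bubble is left. So a minimal fan has
$M_i=m(E_i)=1$, and its radii are that critical point. The radii determine
the sides $D_{ij}$ of the three triangles $O_iO_jO_k$, and these are
coherently oriented because the $\tau_l$ are positive. So they determine
the centers up to an isometry, and with them all vertices and edges.
\end{proof}

\begin{theorem}\label{thm:main}
For $N=5,6,7$ we have $\M(N)=\M^*(N)$. Up to isometries and relabeling,
this set consists of one cluster, whose regions and exterior are
connected. For $N=5$ it is a fan with an axis of symmetry, and
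$13.540\le I(5)\le13.571$. For $N=6$ and $N=7$ it is the flower $\F_N$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:four} and \eqref{eq:roots} give
$I(4)\ge4(\sqrt{\omega_2}+\sqrt{\omega_3})>11.182$. So \eqref{eq:hyp}
holds for $N=5$. By Propositions~\ref{prop:conn} and~\ref{prop:j4}, every
$\E\in\M^*(5)$ is a fan. Its pressures are positive, so its areas are $1$,
and \eqref{eq:roots} gives $I(5)\ge13.540$. It is unique by
Proposition~\ref{prop:fan}. Apply that proposition to $\E$ and to $\E$
labeled in the opposite cyclic order. We obtain an orientation-reversing
isometry of the bounded cluster $\E$ onto itself, which must be a
reflection.

The bound on $I(5)$ gives \eqref{eq:hyp} for $N=6$. By
Propositions~\ref{prop:conn} and~\ref{prop:zero}, every $\E\in\M^*(6)$ is
connected and has exactly one internal region. By
Propositions~\ref{prop:j4} and~\ref{prop:flower}, it is congruent to
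$\F_6$.

Now $I(6)=P(\F_6)>15.776$ gives \eqref{eq:hyp} for $N=7$. The same
propositions, together with Proposition~\ref{prop:j5}, show that every
$\E\in\M^*(7)$ is congruent to $\F_7$.

In all three cases the weak minimizers have unit areas, so
$\M(N)=\M^*(N)$.
\end{proof}

The estimates of Section~\ref{sec:gen} hold for every $N\ge3$. However,
Proposition~\ref{prop:conn} needs the lower bound to be within about
$0.21$ of a competitor, and we have not obtained this for $N\ge8$. We
leave those cases open.

\end{document}
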